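# Linearly many positive solutions of the Lane–Emden problem in multiply connected planar domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega$ be any smooth bounded planar domain with at least one hole. We prove that for large $p$ the Lane–Emden problem in $\Omega$ has a positive solution with exactly $k$ spikes for every $k\le(1-o(1))\,\mathcal C p/8\pi$, where $\mathcal C$ is the least capacity of a non-contractible loop. The linear order in $p$ is optimal in every domain, and the constant is optimal in every doubly connected domain. In an annulus we also prove uniqueness up to rotation when $k$ is large. This gives the exact asymptotic number of solutions in each energy window.

## 1. Introduction and main results

This paper concerns the solutions of

$$
-\Delta u=u^p,\quad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega, \tag{1.1}
$$

for large $p$, where $\Omega\subset\mathbb R^2$ is a smooth bounded domain with $g$ holes.

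If $\Omega$ is convex the solution is unique. This conjecture of Dancer was recently proved in [BCDT, CLPZZ]. In other domains the basic question is how many solutions there are.

The existing theory describes solutions under the assumption
$$p\int_\Omega|\nabla u|^2\le C. \tag{1.2}$$
Write the Green function as $G(x,y)=\frac1{2\pi}\log\frac1{|x-y|}-H(x,y)$ and put $R(x)=H(x,x)$. Under (1.2), solutions have a bounded number $k$ of spikes, of height close to $\sqrt e$, located near a critical point of the Kirchhoff–Routh function $\sum_jR(x_j)-\sum_{j\ne l}G(x_j,x_l)$; see [DIP, DGIP, T]. At a nondegenerate critical point, Ianni, Luo and Yan [ILY] computed the Morse index and the degree of these solutions and proved their local uniqueness. Assumption (1.2) always holds if $g=0$ [B]. If $g\ge1$, each fixed $k$ occurs once $p$ exceeds an unspecified threshold depending on $k$ [EMP].

These results fix $k$ and then let $p\to\infty$. They do not say how many spikes, or how many solutions, a given large $p$ allows. We address this question without (1.2), and with no symmetry or nondegeneracy assumption.

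A *spike* of a solution $u$ is a local maximum point $x$ with $u(x)^{p-1}\ge p^{20}$. Under (1.2) this agrees with the usual notion. For $g\ge 1$ let
$$
\mathcal C=\inf\Big\{\int_\Omega|\nabla\varphi|^2:\ \varphi\in H^1_0(\Omega)\cap C(\Omega),\ \varphi\ge1\text{ on some Jordan curve not contractible in }\Omega\Big\}.
$$
This is a positive conformal invariant. For the annulus $\mathbb A_L=\{e^{-L}<|x|<e^L\}$, integration along rays gives $\mathcal C=4\pi/L$.

**Theorem 1.1.** *Let $g\ge1$ and $\tau\in(0,1)$. There is $p_0$ such that, for $p\ge p_0$ and every integer*
$$1\le k\le(1-\tau)\frac{\mathcal C}{8\pi}\,p, \tag{1.3}$$
*problem (1.1) has a solution with exactly $k$ spikes. If $g\ge2$ and the solutions with $k$ spikes are nondegenerate, there are at least $\binom{k+g-2}{k}$ of them. No solution has more than $C(\Omega)\,p$ spikes.*

So every multiply connected domain carries at least $(1-o(1))\mathcal Cp/8\pi$ solutions. When all solutions are nondegenerate there are also at least $c\,p^{g-1}$.

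With one hole the constant in (1.3) is sharp, and the solutions can be classified. We call $\int_\Omega|\nabla u|^2$ the energy of $u$.

**Theorem 1.2.** *Let $\Omega$ be conformally equivalent to $\mathbb A_L$.*

*(i) As $p\to\infty$, the largest number of spikes of a solution is $(1+o(1))\,p/2L$, and all solutions have energy at most $\mathcal C+o(1)$.*

*Given $\tau\in(0,1)$, there are $k_0,p_0$ such that the following holds for $p\ge p_0$.*

*(ii) Let $k\ge k_0$ and $\alpha:=2Lk/p\le1-\tau$. There are a closed $C^1$ curve $s\mapsto u_s$ in $H^1_0(\Omega)$ and a $C^1$ function $\mathcal J$ on it such that $u_s$ solves (1.1) if and only if $\mathcal J'(s)=0$. This gives at least two solutions. They have exactly $k$ spikes, of height $e^{(1-\alpha)/2}+o(1)$, and energy $\mathcal C\alpha e^{1-\alpha}+o(1)$.*

*(iii) Every solution with energy at most $(1-\tau)\mathcal C$ and at least $k_0$ spikes lies on one of these curves.*

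**Theorem 1.3.** *Let $\Omega=\mathbb A_L$, let $\tau,k_0,p_0$ be as above, and let $p\ge p_0$. Two solutions with energy at most $(1-\tau)\mathcal C$ and the same number $k\ge k_0$ of spikes differ by a rotation. For $0<\alpha_1<\alpha_2<1$, the number of solutions, up to rotation, with energy between $\mathcal C\alpha_1e^{1-\alpha_1}$ and $\mathcal C\alpha_2e^{1-\alpha_2}$ is*
$$\big(\alpha_2-\alpha_1+o(1)\big)\frac p{2L}.$$

We do not determine the optimal constant in (1.3) for $g\ge2$. The classification leaves out $k<k_0$ and energies $\mathcal C-o(1)$. We also say nothing on uniqueness in convex domains of dimension at least three, which remains open.

Several ideas come from earlier work. Passing to the limit in the stress tensor with an unbounded number of vortices is due to Sandier and Serfaty [SS], for the Ginzburg–Landau equations. Gluing Liouville bubbles in weighted spaces goes back to [BP]. The degree in Lemma 5.1 is the one behind the formula of Chen and Lin [CLin]. The Riccati equation in Section 6 is Stieltjes' device for equilibria of point charges. Solutions concentrating on a whole curve were studied in [G] for (1.1) in an annulus, and in [KPV] for the Liouville equation in doubly connected domains.

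The paper is arranged as follows.

- Section 2 recalls known facts and defines the reduced function.
- Section 3 describes arbitrary solutions as spikes standing on a continuous background. The key point is that the background cannot reach the height $1$ in the range (1.3).
- Section 4 identifies the solutions whose background stays below $1$ with the zeros of a finite-dimensional map. This map is explicit up to an error which is exponentially small in $C^1$.
- Section 5 computes the degree of this map, which is nonzero for $g\ge2$.
- Section 6 treats $g=1$, where the degree vanishes.
- Section 7 completes the proofs. Two auxiliary lemmas are proved in the appendices.

Constants $c,C>0$ never depend on $p$, $k$ or the solution. Unless stated otherwise, $o(1)$ refers to $p\to\infty$ and is uniform in the same sense. We write $Gf=\int_\Omega G(\cdot,y)f(y)\,dy$ and $\Gamma=\frac1{2\pi}\log\frac1{|\cdot|}$.

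## 2. Basic results

### 2.1. Known facts

**(K1)** [KS] For $p\ge2$ all solutions satisfy $\|u\|_\infty\le C$.

**(K2)** [FLN], see also [KS]. There is $d_0>0$ such that, for $p\ge2$, $\int_\Omega u^p\le C$ and $u^p\le C$ within distance $4d_0$ of $\partial\Omega$. Indeed, testing with the first eigenfunction $\varphi_1$ bounds $\int u^p\varphi_1$. The planar Kelvin transform and moving planes show that, for $x$ near $\partial\Omega$, one has $u\ge u(x)$ on a set of measure at least $c$ at distance at least $c$ from $\partial\Omega$.

**(K3)** [CLi] The only solution of $-\Delta U=e^U$ in $\mathbb R^2$ with $U\le U(0)=0$ and $\int e^U<\infty$ is $U(y)=-2\log(1+|y|^2/8)$. It has $\int e^U=8\pi$.

**(K4)** The Beurling transform $\mathcal S$, with kernel $-1/(\pi z^2)$, satisfies $\partial_{\bar z}\mathcal S=\partial_z$ and is of weak type $(1,1)$. Hence
$$\int_E|\mathcal S\nu|^{1/2}\le C|E|^{1/2}\|\nu\|^{1/2}$$
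whenever $\nu$ is an integrable function or a finite sum of point masses, with total variation $\|\nu\|$.

**(K5)** [EMP] If $g\ge1$ and $k$ is fixed, then for all large $p$ there are solutions with $p\int u^{p+1}\to8\pi ek$.

### 2.2. The radial profile and the reduced function

Let $w=w_p$ be the radial solution of $-\Delta w=(1+w/p)_+^p$ in $\mathbb R^2$ with $w(0)=0$. Then $w\to U$ in $C^2_{loc}$. Since $-rw'(r)$ is nondecreasing, $w\le C-\frac{15}4\log(1+|y|)$ for large $p$. It follows that
$$\gamma_p:=\frac1{2\pi}\int(1+w/p)_+^p\to4,\qquad w=-\gamma_p\log|y|+O(1)\quad\text{for }|y|\ge1 .$$

For $m\in[1,2]$ put
$$\varepsilon=(pm^{p-1})^{-1/2},\qquad V_m(\xi)=m\Big(1+\frac{w(\xi/\varepsilon)}p\Big),\qquad q=\frac{\gamma_p}p,\qquad \Lambda(m)=m(1-2\log m).$$
Then $V_m=\Gamma*(V_m)_+^p+\text{const}$ and $\int(V_m)_+^p=2\pi qm$. A change of variables gives
$$\big(\Gamma*(V_m)^p_+\big)(0)-m=q\,\psi'(m),\qquad \psi'(m):=\frac{p-1}2\,m\log\frac m{M_p}, \tag{2.1}$$
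with a constant $M_p\to\sqrt e$. Also $V_m=\Lambda(m)+o(1)$ on $|\xi|=p^{-30}$. From $1+t\le e^t$ we get, for $|\omega|\le1/p$ and $0\le i\le3$,
$$(V_m+\omega)_+^{p-i}\le CE_m,\qquad E_m(\xi):=\varepsilon^{-2}(1+|\xi|/\varepsilon)^{-7/2}. \tag{2.2}$$
Note that $\Lambda(1)=1$ and $\Lambda(\sqrt e)=0$. For $m\ge1$ we have $\Lambda'(m)=-1-2\log m\le-1$ and $m\Lambda(m)\le1$.

The reduced function of heights $m_j$ and positions $x_j$ is
$$\mathcal W(m,x)=\sum_j\psi(m_j)+\pi\mathcal K(m,x),\qquad \mathcal K=\sum_{j\ne l}m_jm_lG(x_j,x_l)-\sum_jm_j^2R(x_j).$$

## 3. Asymptotic behavior without an energy bound

In this section $u$ is any solution, $\mu=u^p\,dx$ and $F=u^{p+1}/(p+1)$.

### 3.1. The spikes

**Lemma 3.1.** *For every disk, $\mu(B_r(x))\le C(r^{1/2}+1/p)$.*

*Proof.* By (K2) we may assume $\operatorname{dist}(x,\partial\Omega)\ge2d_0$ and $r\le d_0$. Let $\Theta(r)=r^{-1}\int_{B_r(x)}|\nabla u|$. Then $\Theta(d_0)\le C$, and testing with a cutoff gives $\mu(B_{r/2})\le C\Theta(r)$. By (K1), $\int_{B_{r/2}}F\le C\Theta(r)/p$.

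The equation gives $\partial_{\bar z}(u_z^2)=-\frac12\partial_zF$. So $\phi=u_z^2+\frac12\mathcal S(F1_{B_{r/2}})$ is holomorphic in $B_{r/2}$. Since $|\phi|^{1/2}$ is subharmonic, (K4) yields
$$r\sup_{B_{r/4}}|\phi|^{1/2}\le C\Theta(r)+C(\Theta(r)/p)^{1/2}.$$
Using (K4) again, for $\vartheta<1/4$,
$$\Theta(\vartheta r)\le C\vartheta\,\Theta(r)+C(\Theta(r)/p)^{1/2}\le2C\vartheta\,\Theta(r)+C_\vartheta/p .$$
Fix $\vartheta$ with $2C\vartheta\le\vartheta^{1/2}$ and iterate. ∎

We say that $u$ *has a bubble at* $x_p$ if $\frac pm\big(u(x_p+\varepsilon y)-m\big)\to U$ in $C^2_{loc}$, where $m=u(x_p)$ and $\varepsilon=(pm^{p-1})^{-1/2}$.

**Lemma 3.2.** *Consider a sequence of solutions with $p\to\infty$, and disks $B_r=B_{r_p}(z_p)$ with $r\le p^{-4}$ and $\operatorname{dist}(z_p,\partial\Omega)\ge d_0$.*

*(a) If $pr^2u(z_p)^{p-1}\to\infty$, then $\liminf p\mu(B_r)\ge8\pi$.*

*(b) If $p\mu(B_{Kr}\setminus B_{r/K})\to0$ for each fixed $K$, then uniformly on $\partial B_r$*
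$$pr^2u^{p-1}\to0,\qquad p\nabla u(x)=-\frac{p\mu(B_r)}{2\pi}\,\frac{x-z_p}{r^2}+o(1/r).$$

*Proof.* (a) Let $x_p$ maximize $(r-|x-z_p|)^2u^{p-1}$ in $B_r$. Then $u(x_p)\ge1$ and $(r-|x_p-z_p|)/\varepsilon\to\infty$. The rescaled functions are at most $o(1)$ on compact sets. By Harnack's inequality, Lemma 3.1 and (K3), $u$ has a bubble at $x_p$, and (a) follows.

(b) By (a), $pr^2u^{p-1}\le C$ on $B_{2r}\setminus B_{r/2}$. Differentiate $pu=pG(u^p)$ at a point $x$ with $\frac34r\le|x-z_p|\le\frac54r$. The disk $B_{r/K}$ gives the main term up to $O(1/(Kr))$. The annulus $B_{Kr}\setminus B_{r/K}$ gives $o(1/r)$, because its mass tends to zero and its density near $x$ is $O(r^{-2})$. The set $B_{p^{-2}}\setminus B_{Kr}$ gives $O(1/(Kr))$ by Lemma 3.1. The rest, including $H$, gives $O(p^3)=o(1/r)$. This proves the gradient formula, and the bound $p|\nabla u|\le C/r$.

If $pr^2u^{p-1}\ge c$ at a point $x\in\partial B_r$, this bound gives $p\mu(B_{r/4}(x))\ge c'$, a contradiction. ∎

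**Proposition 3.3.** *For large $p$, if $u(z)^{p-1}\ge p^{20}$ then there is a spike $x$ with $p|z-x|^2u(z)^{p-1}\le C$. Every spike $x$, of height $m$, has the following properties, uniformly as $p\to\infty$.*

*(a) $u$ has a bubble at $x$, and $p\mu(B_{p^{-5}}(x))=8\pi m+o(1)$.*

*(b) $x$ is the only critical point of $u$ in $B_{p^{-5}}(x)$.*

*(c) $p|y-x|^2u(y)^{p-1}\to0$ if $|y-x|\le p^{-5}$ and $|y-x|/\varepsilon\to\infty$.*

*Proof.* It suffices to argue along sequences. Let $u(z)^{p-1}\ge p^{20}$. By (K2), $z$ is at distance at least $4d_0$ from $\partial\Omega$. By Lemma 3.1 and the pigeonhole principle there is $r$, with $p^{-5}\ll r\le p^{-4}$, for which $B_r=B_r(z)$ satisfies the hypothesis of Lemma 3.2(b).

Let $\mathcal M=p\mu(B_r)$, and let $m=\max_{\bar B_r}u$ be attained at $x$. The Pohozaev identity
$$2\int_{B_r}F=r\int_{\partial B_r}\Big(F+u_\nu^2-\tfrac12|\nabla u|^2\Big)$$
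and Lemma 3.2(b) give
$$\mathcal M^2=8\pi p\int_{B_r}u^{p+1}+o(1)\le8\pi m\mathcal M+o(1).$$
By Lemma 3.2(a), $|x-z|=o(r)$. So $x$ is a spike, and as in that lemma $u$ has a bubble at $x$. The bubble alone contributes $8\pi m+o(1)$ to $\mathcal M$. Hence $\mathcal M=8\pi m+o(1)$, and the mass outside the bubble tends to zero.

Lemma 3.2(b) therefore applies to $B_{r'}(x)$ whenever $\varepsilon\ll r'\le r/2$. Together with the convergence to $U$, this gives (a)–(c) for $x$ and the bound at $z$. If $z$ is itself a spike, then $z=x$ by (b). ∎

Let $x_1,\dots,x_k$ be the spikes and $m_j=u(x_j)$. They are at least $p^{-5}$ apart, so
$$8\pi k/p\le(1+o(1))\,\mu(\Omega),\qquad\text{and in particular}\quad k\le C_0p. \tag{3.1}$$
We take $C_0\ge\mathcal C/8\pi$.

### 3.2. The background

Put $\rho=p^{-30}$ and $\Omega'=\bar\Omega\setminus\bigcup_jB_\rho(x_j)$. Define
$$h(x)=\int\min\{G(x,y),\log p\}\,d\mu(y),\qquad \mathbf h(u)=\max_{\bar\Omega}h .$$

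**Lemma 3.4.** *We have $h(x_j)=\Lambda(m_j)+o(1)$, and $u=h+o(1)$ on $\Omega'$.*

*Proof.* The difference $u(x)-h(x)=\int(G-\log p)_+\,d\mu$ involves only $B_{p^{-6}}(x)$, which has mass $O(1/p)$. At $x_j$, Proposition 3.3(a) shows that it equals
$$\frac{4m_j+o(1)}p\log\frac1{\varepsilon_j}+o(1)=2m_j\log m_j+o(1).$$
If $x\in\Omega'$, Proposition 3.3 gives $u^p\le Cp^{60}$ on $B_{p^{-40}}(x)$. Outside that disk $G\le C\log p$. So the difference is $O(p^{-1}\log p)$. ∎

**Proposition 3.5.** *Let $g\ge1$. Any sequence of solutions with $p\to\infty$ has a subsequence along which $\mu\rightharpoonup\mu_\infty$ and $h\to u_\infty:=G\mu_\infty$ uniformly. The number $h_\infty=\max u_\infty$ satisfies $h_\infty\le1$ and*
$$\mathcal C\,h_\infty^2\le\int u_\infty\,d\mu_\infty. \tag{3.2}$$
*If $\Omega$ is conformal to $\mathbb A_L$ and $t\in(-L,L)$ is the logarithm of the radius in $\mathbb A_L$, then $u_\infty=h_\infty(1-|t|/L)$ and $\mu_\infty(\Omega)=\mathcal Ch_\infty$.*

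*Proof.* By Lemma 3.1, the contribution of $B_r(x)$ to $h(x)$ is at most
$$\int_0^{\log p}\mu\big(B_{\min(r,\,Ce^{-2\pi s})}(x)\big)\,ds\le Cr^{1/4}+o(1).$$
Away from the diagonal $G$ is uniformly continuous. So $h\to u_\infty$ uniformly and $u_\infty\in C(\bar\Omega)$. Hence $u_\infty\in H^1_0$ and $\int|\nabla u_\infty|^2=\int u_\infty\,d\mu_\infty$. Moreover $u\to u_\infty$ in $W^{1,1}$, and $u_\infty\le1$ because $\int u^p\le C$.

The functions $u_z^2+\frac12\mathcal S(F1_\Omega)$ are holomorphic and bounded in $L^{1/2}$. The second term tends to zero in $L^{1/2}$ by (K4). Therefore $\phi=(\partial_zu_\infty)^2$ is holomorphic.

Assume $u_\infty\not\equiv0$. Near a point where $\phi\ne0$, use the coordinate $\zeta=\int\sqrt\phi\,dz$. Then $\partial_\zeta u_\infty=\pm1$ almost everywhere. Being superharmonic, $u_\infty$ is a concave function of $\operatorname{Re}\zeta$ with slopes $\pm2$.

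Let $s\in(0,h_\infty)$ avoid the countably many values of $u_\infty$ at zeros of $\phi$. Then $\{u_\infty=s\}$ is a nonempty compact one-dimensional manifold along which $\phi\,dz^2<0$. On each of its components $\phi$ has winding number $-2$. By the argument principle, the component does not bound a disk in $\Omega$. Thus $u_\infty/s$ is admissible in the definition of $\mathcal C$. Letting $s\to h_\infty$ gives (3.2).

In the doubly connected case use $\zeta=t+i\theta$. By (K2), $u_\infty$ is $C^1$ near the boundary. So $(\partial_\zeta u_\infty)^2$ is real and nonnegative on the boundary, hence constant. The formulas follow. ∎

For heights $m_j$ and points $x_j$ put
$$\bar h(m,x)=\max_y\ \frac{8\pi}p\sum_jm_j\min\{G(y,x_j),\log p\}.$$

**Corollary 3.6.** *Let $g\geq 1$. Every solution satisfies $\mathcal C\,\mathbf h(u)^2\le\int|\nabla u|^2+o(1)$. If $\mathbf h(u)\le1-\delta$ for a fixed $\delta>0$, then for large $p$ we have $1+\delta/3\le m_j\le\sqrt e+o(1)$ and $u^p\le e^{-cp}$ on $\Omega'$. Moreover*
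$$\mathbf h(u)=\bar h(m,x)+o(1),\qquad \int|\nabla u|^2=\frac{8\pi}p\sum_j\big(m_j^2+o(1)\big)+O(e^{-cp}), \tag{3.3}$$
$$\mathcal C\,\mathbf h(u)^2\le8\pi k/p+o(1). \tag{3.4}$$

*Proof.* By Proposition 3.5, $\mathcal C\mathbf h(u)^2\le\int h\,d\mu+o(1)$. Since $h\le u$, the first claim follows. The bounds on $m_j$ and $u^p$ come from Lemma 3.4. Proposition 3.3(a) then gives (3.3), since the truncated Green function has gradient $O(p^7)$ near the spikes. Finally,
$$\int h\,d\mu=\frac{8\pi}p\sum_jm_j\Lambda(m_j)+o(1)\le\frac{8\pi k}p+o(1).\qquad∎$$

## 4. The finite-dimensional reduction

Fix $\delta\in(0,\frac1{10})$. For $k\le C_0p$ let $\mathcal D=\mathcal D_{k,p}$ be the open set of $(m,x)\in\mathbb R^k\times\Omega^k$ with
$$1+\tfrac\delta4<m_j<2,\qquad \operatorname{dist}(x_j,\partial\Omega)>\tfrac1p,\qquad |x_j-x_l|>\tfrac12p^{-5}\ \ (j\ne l),\qquad \bar h(m,x)<1-\delta .$$
On $\mathcal D$ the scales $\varepsilon_j$ are exponentially small in $p$. We call a $C^1$ map *negligible* if it and its first derivatives are $O(e^{-cp})$, with $c=c(\delta,\Omega)$.

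Let $\chi$ be a fixed radial cutoff, rescaled so that $\chi=1$ on $B_\rho$ and $\chi=0$ outside $B_{2\rho}$. Put $\hat\chi=\chi(\cdot/2)$, $V_j=V_{m_j}$ and
$$v^0=2\pi q\sum_jm_jG(\cdot,x_j).$$

**Proposition 4.1.** *For large $p$ there are $C^1$ maps $u:\mathcal D\to C^1(\bar\Omega)\cap H^1_0$ and $(A_j,B_j):\mathcal D\to\mathbb R\times\mathbb R^2$, continuous in $p$, such that $u(x_j)=m_j$, $\nabla u(x_j)=0$ and*
$$-\Delta u=u_+^p+\sum_j\Delta\pi_j,\qquad \pi_j(y)=\hat\chi(y-x_j)\big(A_j+B_j\cdot(y-x_j)\big). \tag{4.1}$$
*They commute with relabelling and with the isometries of $\Omega$, and have the following properties.*

*(a) The maps $A_j-q\,\partial_{m_j}\mathcal W$ and $B_j-\frac q{m_j}\nabla_{x_j}\mathcal W$ are negligible. So is $u+\sum\pi_j-v^0$ on $\Omega'$.*

*(b) If $A=B=0$, then $u$ solves (1.1), its spikes are exactly the $x_j$, and $\mathbf h(u)=\bar h(m,x)+o(1)$.*

*(c) Every solution with $\mathbf h(u)\le1-2\delta$ arises in this way from its spikes and their heights.*

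*Proof.* Let $\mathcal X$ be the space of $\omega\in C^1(\bar B_{2\rho})$ with $\omega(0)=0$ and
$$\|\omega\|=\sup|\xi|^{-1/2}|\nabla\omega(\xi)|<\infty .$$
Let $Tv=v-v(0)-\nabla v(0)\cdot\xi$. The unknowns are $\omega_j\in\mathcal X$ and $f\in C^1(\bar\Omega)$, in the set
$$\mathcal B=\{\|\omega_j\|\le1\text{ for all }j,\ \|f\|_{C^1}\le1/p\},$$
with the maximum of these norms. Define
$$s_j=\chi\,(V_j+\omega_j)_+^p,\qquad v=G\Big(f+\sum_js_j(\cdot-x_j)\Big),$$
$$A_j=v(x_j)-m_j,\qquad B_j=\nabla v(x_j),\qquad u=v-\sum_j\pi_j .$$
We solve
$$\omega_j=T\big[v(x_j+\cdot)-V_j\big],\qquad f=\Big(1-\sum_j\chi(\cdot-x_j)\Big)u_+^p. \tag{4.2}$$
The first equation says that $u(x_j+\cdot)=V_j+\omega_j$ on $B_{2\rho}$. So (4.2) implies (4.1).

Each $\omega_j$ lives in a frame centered at $x_j$, so differentiating in $x_j$ never produces a factor $1/\varepsilon_j$. The right sides of (4.2) are $C^1$ in $(m,x,\omega,f)$. Indeed, potentials of $C^1$ sources are $C^{2,3/4}$, and translation is $C^1$ from $C^{2,3/4}$ to $C^{1,1/2}$.

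*Step 1. Estimates on $\mathcal D\times\mathcal B$.* The function $\partial_mV_m$ is bounded on $B_{2\rho}$ and on $\{V_m>0\}$. So by (2.2), the difference $s_j-\chi(V_j)^p_+$ and its derivatives in $(m_j,\omega_j)$ are bounded by $p^CE_{m_j}|\xi|^{3/2}$. Its $L^1$ norm with weight $|\xi|^{-1}$ is $O(p^C\varepsilon_j^{1/2})$. The tail $(1-\chi)(V_j)_+^p$ is negligible in $L^1$ with weight $|\xi|^{-1}+\log(2+|\xi|)$. Also $s_j$ is negligible in $C^1(\{|\xi|\ge\rho/2\})$.

Apply Newton's theorem and the mean value property of $H$ to the radial sources $\chi(V_j)_+^p$, and use (2.1). Up to negligible terms,
$$v=v^0+Gf\ \text{ on }\Omega',\qquad A_j=q\,\partial_{m_j}\mathcal W+Gf(x_j),\qquad B_j=\frac q{m_j}\nabla_{x_j}\mathcal W+\nabla Gf(x_j). \tag{4.3}$$

Let $v_j^0=v^0-2\pi qm_j\Gamma(\cdot-x_j)$ and $P_j=p\chi(V_j)_+^{p-1}$. The first equation in (4.2) becomes
$$\omega_j-T\Gamma*(P_j\omega_j)=T\big[(v_j^0+Gf)(x_j+\cdot)\big]+r_j. \tag{4.4}$$
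Here $r_j$ is negligible in $\mathcal X$. Its only new ingredient is the quadratic remainder of $s_j$. This is bounded, with its derivatives in $(m_j,\omega_j)$, by $p^CE_{m_j}|\xi|^3\le p^C\varepsilon_j^{3/2}|\xi|^{-1/2}$, so (A.1) applies.

Since $|D^2v_j^0|\le Cp^{10}$ on $B_{4\rho}(x_j)$, the term containing $v_j^0$ has norm $O(p^{-5})$. The term containing $Gf$ has norm at most $C\rho^{1/2}\|f\|_{C^1}$.

On $\Omega'$ we have $v\le\bar h+o(1)$. Indeed, at each point at most one $G(\cdot,x_j)$ exceeds $\log p$, and it is $O(\log p)$. For $\rho\le|\xi|\le4\rho$,
$$v(x_j+\xi)-A_j-B_j\cdot\xi=V_j(\xi)+o(1)\le\Lambda(m_j)+o(1)\le1-\delta/4+o(1).$$
Hence $u\le1-\delta/5$ on $\Omega'$. The derivatives of $u$ that occur there are $O(p^C)$. So the right side of the second equation in (4.2) is negligible.

*Step 2. The fixed point.* By (2.2) and $w\to U$, Lemma A.1 applies to $P_j$. After inverting the left side of (4.4), system (4.2) becomes a contraction of $\mathcal B$. Its unique fixed point is continuous in $p$ and $C^1$ in $(m,x)$, with derivatives $O(p^C)$. The second equation then shows that $f$ is negligible, and (4.3) gives (a). Equivariance follows from uniqueness.

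*Step 3. Proof of (b).* Here $u=v>0$ solves (1.1). Each $x_j$ is a critical point with $u(x_j)^{p-1}\ge p^{20}$. By Proposition 3.3 it is a spike, and the only one in $B_\rho(x_j)$. Elsewhere $u<1$. Up to negligible terms, $\mu$ consists of masses $2\pi qm_j$ in the disks $B_{2\rho}(x_j)$. This gives the formula for $\mathbf h(u)$.

*Step 4. Proof of (c).* By Section 3, $(m,x)\in\mathcal D$. The functions $\omega_j=u(x_j+\cdot)-V_j$ and $f=(1-\sum\chi(\cdot-x_j))u^p$ satisfy (4.2) with $A=B=0$. It remains to see that they lie in $\mathcal B$.

On $\Omega'$ we have $u\le1-\delta$ by Lemma 3.4, and $|\nabla u|\le p^C$ by Green's formula. So $f$ is exponentially small in $C^1$. Put
$$\tilde P_j=\chi\,\frac{(V_j+\omega_j)^p-(V_j)_+^p}{\omega_j}.$$
By Proposition 3.3(a),(c) and (2.2), Lemma A.1 applies to $\tilde P_j$. Since $\mu(\Omega)\le C$ and the spikes are $p^{-5}$ apart, $\omega_j-T\Gamma*(\tilde P_j\omega_j)$ has norm $O(p^{-5})$, as in (4.4). Hence $\|\omega_j\|\le Cp^{-5}$. ∎

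## 5. The degree counting formula

Let $\mathrm{Conf}_k$ be the set of $k$-tuples of distinct points of $\Omega$.

**Lemma 5.1.** *Locally uniformly for $m\in(0,\infty)^k$, we have $|\nabla_x\mathcal K|\to\infty$ as $x$ leaves the compact subsets of $\mathrm{Conf}_k$. The Brouwer degree of $\nabla_x\mathcal K$ is*
$$D_k=\prod_{i=0}^{k-1}(1-g-i).$$

*Proof.* Take a sequence converging in $\bar\Omega^k$, and let $I$ be the set of indices with $x_j\to a$.

If $a\in\Omega$, then
$$\sum_{j\in I}(x_j-a)\cdot\nabla_{x_j}\mathcal K\to-\frac1{2\pi}\sum_{j,l\in I,\ j\ne l}m_jm_l. \tag{5.1}$$
If $a\in\partial\Omega$, flatten the boundary by a conformal coordinate $z$ vanishing at $a$. Up to smooth terms, $2\pi G=\log\big(|z-\bar z'|/|z-z'|\big)$ and $-2\pi R=\log\operatorname{Im}z$. Hence
$$\sum_{j\in I}z_j\cdot\nabla_{z_j}\mathcal K\to\frac1{2\pi}\sum_{j\in I}m_j^2. \tag{5.2}$$
These two limits prove the first claim. In particular the degree does not depend on $m$.

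For $k=1$ the field $-\nabla R$ points inward near $\partial\Omega$, so it has degree $1-g$. For $k\ge2$ take $m_1=\dots=m_{k-1}=1$. The field $X=(m_j^{-1}\nabla_{x_j}\mathcal K)_j$ extends continuously to $m_k\in[0,1]$.

Its zeros stay in a compact set. Otherwise (5.1) and (5.2) force $m_k\to0$, with $(x_1,\dots,x_{k-1})$ in a compact subset of $\mathrm{Conf}_{k-1}$ and with $x_k$ tending to another $x_l$ or to $\partial\Omega$. Now
$$X_k=2\sum_{l<k}\nabla G(x_k,x_l)-m_k\nabla R(x_k).$$
In the first case $|X_k|\to\infty$. In the second case $X_k$ points inward, by Hopf's lemma. Both contradict $X_k=0$.

At $m_k=0$ the first $k-1$ components of $X$ do not depend on $x_k$. The last one points inward on $\partial\Omega$ and has $k-1$ poles of index $1$. By the Poincaré–Hopf theorem its degree in $x_k$ is $1-g-(k-1)$. The product formula and induction finish the proof. ∎

**Proposition 5.2.** *Let $g\ge1$, $\tau\in(0,1)$ and $\delta=\tau/10$. For large $p$ and all $k$ satisfying (1.3), the map $(A,B)$ has degree $D_k$ on $\mathcal D_{k,p}$.*

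*Proof.* A zero of $(A,B)$ gives a solution with $k$ spikes and $\mathbf h(u)\le1-\delta/2$. By (3.4) and (1.3), this improves to
$$\mathbf h(u)\le\sqrt{1-\tau}+o(1)\le1-4\delta .$$
Section 3 then gives
$$1+\delta\le m_j\le1.7,\qquad\operatorname{dist}(x_j,\partial\Omega)\ge4d_0,\qquad|x_j-x_l|\ge p^{-5},\qquad\bar h\le1-3\delta .$$
This holds for all $p\ge p_0(\tau,\Omega)$, uniformly in $k$.

Now fix $k$ and increase $p$. Condition (1.3) persists, and the zeros stay away from $\partial\mathcal D_{k,p}$. So the degree does not change, and we may compute it as $p\to\infty$ with $k$ fixed.

By Proposition 4.1(a) and Lemma 5.1, the zeros then stay in a fixed compact subset of $(1+\frac\delta4,2)^k\times\mathrm{Conf}_k$. Locally uniformly,
$$(A_j,\,B_j/q)\to\Big(2m_j\log\frac{m_j}{\sqrt e},\ \frac\pi{m_j}\nabla_{x_j}\mathcal K\Big).$$
The limit map has degree $D_k$. ∎

## 6. Doubly connected domains

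Let $\Phi$ map the cylinder $\Sigma=\{\zeta=t+i\theta:|t|<L,\ \theta\in\mathbb R/2\pi\mathbb Z\}$ conformally onto $\Omega$. Separation of variables gives
$$2\pi G(\Phi(\zeta),\Phi(\zeta'))=K_0(\zeta-\zeta')+K_1(\zeta,\zeta'),$$
where
$$K_0(\zeta)=-\log|2\sinh(\zeta/2)|,\qquad K_1=\sum_{n\in\mathbb Z}h_{|n|}(t,t')e^{in(\theta-\theta')},$$
$$h_0=\frac L2-\frac{tt'}{2L},\qquad h_n=\frac{e^{-2nL}\cosh n(t-t')-\cosh n(t+t')}{2n\sinh2nL}.$$
For $x_j=\Phi(\zeta_j)$ we have $\mathcal W=\mathcal W_0+\mathcal W_1$, with
$$\mathcal W_0=\sum_j\psi(m_j)+\frac12\sum_{j\ne l}m_jm_lK_0(\zeta_j-\zeta_l)+\frac12\sum_{j,l}m_jm_lK_1(\zeta_j,\zeta_l),\qquad \mathcal W_1=\frac12\sum_jm_j^2\log|\Phi'(\zeta_j)| .$$

Let $\alpha=2Lk/p\le1-\tau$ and $\delta=\tau/10$. Consider the polygon $\zeta_j^0=i(s+2\pi j/k)$, and define $m_*$ by
$$\frac{p-1}2\log\frac{m_*}{M_p}=\log k-\sum_lK_1(\zeta_1^0,\zeta_l^0).$$
Then $m_*=e^{(1-\alpha)/2}+o(1)$. With all heights equal to $m_*$, the polygon is a critical point of $\mathcal W_0$. The derivatives in $m_j$ vanish by the choice of $m_*$, and those in $\zeta_j$ vanish by symmetry.

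Write
$$m_j=m_*(1+\beta_j),\qquad \zeta_j=\zeta_j^0+\xi_j,\qquad \xi_j=t_j+i\vartheta_j .$$
Let $E$ be the space of $z=(\beta,t,\vartheta)\in\mathbb R^{3k}$ with $\sum\vartheta_j=0$, and put $z^*=(\beta,-t,\vartheta)$. With $d_{jl}=2|\sin(\pi(j-l)/k)|$, define
$$\|z\|^2=p\sum_j\beta_j^2+k\sum_j|\xi_j|^2+\sum_{j\ne l}\frac{|\xi_j-\xi_l|^2}{d_{jl}^2},$$
$$[z]=\max_j|\beta_j|+\max_j|\xi_j|+\max_{j\ne l}\frac{|\xi_j-\xi_l|}{d_{jl}}\ \le\ 3\|z\| .$$

Let $\mathcal U=\{z\in E:[z]\le\eta\}$. If $\eta$ is small and $k,p$ are large, these configurations belong to $\mathcal D$. Only the bound on $\bar h$ needs comment. The points within distance $r$ of a given point contribute $O(r\log\frac1r)+o(1)$ to it. The other points contribute a perturbed Riemann sum, and the mean of $2\pi G(y,\cdot)$ over $\{t=0\}$ is at most $L/2$. So $\bar h$ exceeds $\alpha m_*=\Lambda(m_*)+o(1)\le1-\tau/2+o(1)$ by as little as we wish.

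### 6.1. The curve of approximate solutions

**Proposition 6.1.** *Statement (ii) of Theorem 1.2 holds. Moreover, every zero of $(A,B)$ with $z\in\mathcal U$ gives a point of the curve.*

*Proof.* Let $\mathcal F(s,z)$ be the covector $q^{-1}\sum_j(A_j\,dm_j+m_jB_j\cdot dx_j)$, written in the coordinates $(\beta,t,\vartheta)$. By Proposition 4.1(a), $\mathcal F-D\mathcal W$ is negligible. Let $Q=D^2\mathcal W_0(0)$.

*Step 1. Monotonicity.* We claim that on $\mathcal U$
$$|D^2\mathcal W(z)(y,y)-Q(y,y)|\le C([z]+1/k)\|y\|^2. \tag{6.1}$$
For $i=0,1,2$, the derivative $D^iK_0(\zeta_j-\zeta_l)$ differs from its value at the polygon by at most $C[z]d_{jl}^{-i}$. For $i=1,2$ it is $O(d_{jl}^{-i})$. So if $y$ has components $\dot\beta,\dot\xi$, the pair $(j,l)$ changes the Hessian by at most
$$C[z]\big(\dot\beta_j^2+\dot\beta_l^2+|\dot\xi_j-\dot\xi_l|^2/d_{jl}^2\big).$$
The terms with $K_1$ and $\psi$ change it by at most $C[z](p|\dot\beta|^2+k|\dot\xi|^2)$. The Hessian of $\mathcal W_1$ is bounded in the Euclidean norm. Since $k\le Cp$, (6.1) follows.

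By Lemma B.1, $Q(y,y^*)\ge c\|y\|^2$ on $E$. So for small $\eta$ and large $k$,
$$\big(\mathcal F(s,z)-\mathcal F(s,z')\big)(z-z')^*\ge c\|z-z'\|^2\qquad(z,z'\in\mathcal U). \tag{6.2}$$

*Step 2. Solving all equations but one.* Let $\mathbf f=D\mathcal W_1(0)$, and let $z^0\in E$ solve $Qz^0=-\mathbf f$ on $E$. The entries of $\mathbf f$ are samples of uniformly smooth functions of $\theta$. By (B.1), their unitary Fourier coefficients satisfy $\sum(1+|n|)|\hat{\mathbf f}_n|^2\le Ck$.

The form $Q$ does not couple different frequencies, so Lemma B.1 gives
$$p|\hat\beta^0_n|^2+k(1+|n|)\big(|\hat t^0_n|^2+|\hat\vartheta^0_n|^2\big)\le C|\hat{\mathbf f}_n|^2/k .$$
Hence $\|z^0\|\le C$ and $k^2\sum|\xi^0_{j+1}-\xi_j^0|^2\le C/k$. In particular $[z^0]\le Ck^{-1/2}$.

By (6.1), the restriction of $\mathcal F(s,z^0)$ to $E$ has dual norm $O(k^{-1/2})$. By (6.2) and Brouwer's theorem, $\mathcal F(s,\cdot)|_E$ has a zero $z(s)$ with $\|z(s)-z^0\|\le Ck^{-1/2}$, and no other zero in $\mathcal U$. The implicit function theorem shows that $z(s)$ is $C^1$, with derivative $O(p^C)$.

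Let $u_s$ be the function given by Proposition 4.1. Replacing $s$ by $s+2\pi/k$ only relabels the points, so $u_s$ has period $2\pi/k$.

*Step 3. The last equation.* Along the curve, $\mathcal F=\lambda(s)\sum d\vartheta_j$ for some number $\lambda(s)$. This means $A_j=0$ and $m_jB_j=q\lambda\nabla\theta(x_j)$. Put
$$\mathcal J(s)=\frac12\int|\nabla u_s|^2-\frac1{p+1}\int(u_s)_+^{p+1}-\frac12\sum_j\int|\nabla\pi_j|^2 .$$
By (4.1),
$$\mathcal J'(s)=\sum_j\int\Delta\pi_j\ \partial_s\Big(u_s+\sum_l\pi_l\Big).$$
The function $\Delta\pi_j$ is supported in $\Omega'$, where the last factor equals $\partial_sv^0+O(e^{-cp})$. Near $x_j$, $\partial_sv^0$ is the sum of $-2\pi qm_j\,\dot x_j\cdot\nabla\Gamma(\cdot-x_j)$, a radial function and a harmonic function. The last two contribute nothing. Since $\sum_j\nabla\theta(x_j)\cdot\dot x_j=k$,
$$\mathcal J'(s)=-2\pi q\sum_jm_jB_j\cdot\dot x_j+O(e^{-cp})\lambda=-\lambda\,\big(2\pi q^2k+O(e^{-cp})\big).$$
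Therefore $\mathcal J'(s)=0$ if and only if $\lambda=0$, that is, if and only if $u_s$ solves (1.1).

The sum of the angles of the spikes determines $s$ modulo $2\pi/k$. So there are at least two solutions. Their heights are $m_*+O(p^{-1/2})$, and (3.3) gives the energy. ∎

### 6.2. Solutions with many spikes are nearly polygons

**Proposition 6.2.** *Consider solutions with $p\to\infty$, $k\to\infty$ and energy at most $(1-\tau)\mathcal C$. Then eventually $\alpha\le1-\tau$. For a suitable labelling and a suitable $s$, the spikes and heights correspond to some $z\in E$ with $[z]\to0$.*

*Proof.* By Corollary 3.6, $\mathbf h(u)\le1-2\delta$. So by Proposition 4.1, $\nabla_x\mathcal W$ is exponentially small at $(m,x)$. We pass to a subsequence as in Proposition 3.5. By Lemma 3.4,
$$\Lambda(m_j)=h_\infty\big(1-|\operatorname{Re}\zeta_j|/L\big)+o(1). \tag{6.3}$$

*Step 1. A meromorphic function.* Let
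$$Y(\zeta)=-4\pi\,\partial_\zeta\sum_lm_lG(\Phi(\zeta),x_l),\qquad b=\frac12\sum_lm_l,\qquad \wp_l(\zeta)=\frac1{4\sinh^2((\zeta-\zeta_l)/2)} .$$
The function $Y$ is real on $\partial\Sigma$ and has simple poles with residues $m_l$. The poles stay away from $\partial\Sigma$. Since $\nabla_x\mathcal W$ is small, the constant term of $Y$ at $\zeta_l$ is $m_l\Phi''(\zeta_l)/2\Phi'(\zeta_l)+o(1)=O(1)$.

Subtract from $Y^2$ the sum $\sum m_l^2\wp_l$ and suitable bounded multiples of $\coth((\zeta-\zeta_l)/2)$. What remains is holomorphic, and its imaginary part is $O(k)$ in $C^3(\partial\Sigma)$. So it is a constant plus $O(k)$. The mean of $|Y|$ on $\partial\Sigma$ is $b$. Therefore
$$Y^2=b^2+\sum_lm_l^2\wp_l+O\Big(k+\sum_l|\zeta-\zeta_l|^{-1}\Big),\qquad Y'=-\sum_lm_l\wp_l+O(k), \tag{6.4}$$
where distances are measured on the cylinder.

In particular $|Y|=b+O(1)$ on $\partial\Sigma$. The integral of $|Y|$ over $\{t=\pm L\}$ equals $\pi\sum m_l(1\pm\operatorname{Re}\zeta_l/L)$. Hence
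$$\sum_lm_l\operatorname{Re}\zeta_l=O(1). \tag{6.5}$$

*Step 2. Counting.* Let $N(r)$ be the largest number of poles in a disk of radius $r$, and let $M=\sup_{r\ge1/k}N(r)/(kr)\ge1$. We show that $M\le C$. Only small $r$ need be considered.

The number of poles in $B_r$ is at most $Cr^{-1}\int_{B_{2r}}|Y|$. We estimate this integral by (6.4). The poles outside $B_{4r}$ contribute $O(Mk/r)$ to $\sum m_l^2\wp_l$ on $B_{2r}$. For those inside $B_{4r}$ we use (K4). Also $\int_{B_{2r}}\sum|\zeta-\zeta_l|^{-1}\le Ckr$. This gives
$$N(r)\le Ckr+C(Mkr)^{1/2}.$$
So $M\le C+CM^{1/2}$, and $M\le C$.

*Step 3. Local structure.* Fix any sequence of indices $j$, and rescale $Y$ to $b^{-1}Y(\zeta_j+m_jy/b)$. By Step 2, along a subsequence the rescaled poles converge to a discrete set $Z$ containing $0$. By (6.4), the rescaled functions converge off $Z$ to a holomorphic function $Y_\infty$.

By (6.3), $m_l=m_j+o(1)$ when $|\zeta_l-\zeta_j|=O(1/k)$. The poles at distance more than $K/k$ contribute $O(k^2/K)$ to the sums of $\wp_l$ in (6.4), and the error terms are $O(k\log k)$. Hence
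$$Y_\infty'+Y_\infty^2=1 .$$
The residue of $Y_\infty$ at a point of $Z$ is the number of poles converging to it. So $Y_\infty=\coth y$ and $Z=i\pi\mathbb Z$, and each point of $Z$ is the limit of exactly one pole.

*Step 4. Conclusion.* By Step 3, each $\zeta_j$ has a unique successor at $\zeta_j+i\pi m_j/b+o(1/k)$, and likewise a unique predecessor. Over each cycle of this permutation the angular increments add up to a positive multiple of $2\pi$. Over all spikes they add up to $\pi\sum m_j/b+o(1)=2\pi+o(1)$. So there is a single cycle, and it winds once.

Along the cycle $\operatorname{Re}\zeta_j$ varies by $o(1)$. By (6.5), $\operatorname{Re}\zeta_j=o(1)$ for all $j$. By (6.3), $m_j=\bar m+o(1)$, where $\Lambda(\bar m)=h_\infty$. Labelling along the cycle,
$$\zeta_{j+1}-\zeta_j=2\pi i/k+o(1/k).$$
Finally $\mathcal Ch_\infty=\mu_\infty(\Omega)=8\pi\bar mk/p+o(1)$. This says $\alpha=1-2\log\bar m+o(1)$, so $\bar m=m_*+o(1)$. The energy is $\mathcal C\alpha e^{1-\alpha}+o(1)$, which forces $\alpha\le1-\tau$ eventually. Choosing $s$ so that $\sum\vartheta_j=0$, we get $[z]\to0$. ∎

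## 7. The proof of Theorems 1.1–1.3

**Proof of Theorem 1.1.** The upper bound is (3.1).

Let $g\ge2$. Then $|D_k|=k!\binom{k+g-2}k\ne0$. By Propositions 5.2 and 4.1(b), there is a solution with exactly $k$ spikes.

Suppose that $(\dot m,\dot x)$ is in the kernel of $D(A,B)$ at a zero. Differentiating (4.1) gives a solution $\dot u\in H^1_0$ of the linearized equation. It satisfies $\dot u(x_j)=\dot m_j$ and $\nabla\dot u(x_j)=-D^2u(x_j)\dot x_j$. The matrix $D^2u(x_j)$ is invertible by Proposition 3.3(a). So a nondegenerate solution gives nondegenerate zeros. If all solutions with $k$ spikes are nondegenerate, there are thus at least $|D_k|$ zeros, and each solution accounts for at most $k!$ of them.

Let $g=1$. Proposition 6.1 covers $k\ge k_0$. For the finitely many smaller $k$ we use (K5). By Corollary 3.6 and Lemma 3.4, those solutions have $\mathbf h(u)\to0$ and $m_j\to\sqrt e$. By (3.3) they have exactly $k$ spikes. ∎

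**Proof of Theorem 1.2.** Proposition 3.5 gives $\mu(\Omega)\le\mathcal C+o(1)$. So $k\le(1+o(1))p/2L$ by (3.1), and Theorem 1.1 gives the matching lower bound.

For the energy, pass to a subsequence and let $\bar m\ge1$ satisfy $\Lambda(\bar m)=h_\infty$. The measure $\mu_\infty$ lives on the circle $\{t=0\}$. By Lemma 3.4 and Proposition 3.3, $u\le\bar m+o(1)$ at points approaching this circle. Hence
$$\limsup\int u\,d\mu\le\bar m\,\mathcal Ch_\infty=\mathcal C\,\bar m\Lambda(\bar m)\le\mathcal C .$$
This proves (i). Part (ii) is Proposition 6.1.

If (iii) failed for all $k_0,p_0$, there would be counterexamples with $k,p\to\infty$. By Propositions 4.1(c) and 6.2, they would come from zeros of $(A,B)$ with $z\in\mathcal U$. This contradicts Proposition 6.1. ∎

**Proof of Theorem 1.3.** Take $\Phi(\zeta)=e^\zeta$. By equivariance and the uniqueness of $z(s)$, the function $u_s$ is the rotation of $u_0$ by the angle $s$. So each curve is a single orbit of solutions, and uniqueness follows from Theorem 1.2(iii).

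By (3.3), a solution in the given energy window has $k\ge cp$. It therefore lies on one of the curves, for a suitable fixed $\tau$. The orbit with $k$ spikes has energy $\mathcal C\alpha e^{1-\alpha}+o(1)$, where $\alpha=2Lk/p$. Since $\alpha e^{1-\alpha}$ is strictly increasing on $(0,1)$, the count follows. ∎

## Appendix A. The linearized Liouville operator

By scaling,
$$\int_{\mathbb R^2}|\nabla\Gamma(\xi-\eta)-\nabla\Gamma(-\eta)|\,|\eta|^{-1/2}\,d\eta=C|\xi|^{1/2}.$$
Hence
$$\|T\Gamma*f\|\le C\sup|\xi|^{1/2}|f(\xi)|. \tag{A.1}$$
This also holds on the whole plane if $T$ is applied to the kernel.

**Lemma A.1.** *There are absolute constants $\eta_0,C>0$ with the following property. Let $P$ be bounded and supported in $\bar B_{2\rho}$. Suppose that for some $\varepsilon>0$*
$$\sup_{\mathbb R^2}|\xi|^2\,\big|P(\xi)-\varepsilon^{-2}e^{U(\xi/\varepsilon)}\big|\le\eta_0 .$$
*Then $\omega\mapsto\omega-T\Gamma*(P\omega)$ has an inverse on $\mathcal X$ of norm at most $C$.*

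*Proof.* Rescale to $\varepsilon=1$, and work first in the corresponding space on $\mathbb R^2$. The operator $\omega\mapsto T\Gamma*(e^U\omega)$ is compact. Indeed, by (A.1) it is a norm limit of operators whose potentials are supported in annuli. These map bounded sets to functions that are locally bounded in $C^{1,3/4}$ and have gradient $O(\min(|y|,1))$.

A fixed point $\omega$ of this operator solves $-\Delta\omega=e^U\omega$, vanishes to first order at $0$, and is $O(|y|^{3/2})$. Its Fourier mode of order $n\ge0$ is a multiple of the regular solution
$$r^n\Big(n+\frac{8-r^2}{8+r^2}\Big).$$
The condition at the origin excludes $n=0,1$, and the growth excludes $n\ge2$. By the Fredholm alternative, $I-T\Gamma*(e^U\cdot)$ is invertible. By (A.1), replacing $e^U$ by $P$ changes it by at most $C\eta_0$ in norm.

To solve on the disk, extend the right side to the plane, solve there, and restrict. A fixed point on the disk extends by its own formula to a fixed point on the plane, so it vanishes. ∎

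## Appendix B. The Hessian at a regular polygon

We use the unitary discrete Fourier transform, with frequencies $|n|\le k/2$. For $1\le n\le k/2$,
$$\sum_{l=1}^{k-1}\frac{\sin^2(\pi nl/k)}{\sin^2(\pi l/k)}=n(k-n),\qquad \sum_{l=1}^{k-1}\cot\frac{\pi l}k\,\sin\frac{2\pi nl}k=k-2n,$$
$$-\sum_{l=1}^{k-1}\log\Big(2\sin\frac{\pi l}k\Big)\cos\frac{2\pi nl}k=\frac k{2n}-\log k+O(1).$$
The last formula follows from Gauss's digamma theorem; for $n=0$ its left side equals $-\log k$. The first formula gives
$$\sum_{j\ne l}\frac{|a_j-a_l|^2}{d_{jl}^2}=\sum_n|n|(k-|n|)\,|\hat a_n|^2. \tag{B.1}$$

**Lemma B.1.** *For large $k$ and $p$ with $2Lk/p\le1-\tau$, we have $Q(z,z^*)\ge c\|z\|^2$ on $E$.*

*Proof.* The form $Q$ is circulant. By the symmetry $t\mapsto-t$, the variable $t$ decouples from $(\beta,\vartheta)$. We have
$$h_n(0,0)=\frac{\tanh nL-1}{2n},\qquad \partial_t\partial_{t'}h_n(0,0)=-\frac n2(\coth nL-1).$$
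Aliasing in $K_1$ produces errors that are exponentially small in $k$, and we omit them.

Let $1\le n\le k/2$ and $\kappa=k\tanh nL$. By the three sums above, the entries of $Q/m_*^2$ at frequency $\pm n$ are
$$Q_{tt}=-\frac n2(k\coth nL-n),\qquad Q_{\vartheta\vartheta}=\frac n2(\kappa-n),$$
$$|Q_{\beta\vartheta}|=\frac12|\kappa-2n|,\qquad Q_{\beta\beta}=\psi''(m_*)+\frac\kappa{2n}+O(\log k).$$
Clearly $Q_{tt}\le-kn/4$.

By concavity, $\kappa\ge2n\tanh(kL/2)\ge\frac32n$ for large $k$. Hence $Q_{\vartheta\vartheta}\ge ckn$, and
$$\frac\kappa{2n}\,Q_{\vartheta\vartheta}-|Q_{\beta\vartheta}|^2=\frac n4(3\kappa-4n)\ge0 .$$
The remaining part of $Q_{\beta\beta}$ satisfies $\psi''(m_*)+O(\log k)\ge p/6\ge c\,\kappa/2n$. So the $(\beta,\vartheta)$ block is at least $c\operatorname{diag}(p,kn)$.

For $n=0$ we have $\hat\vartheta_0=0$, $Q_{tt}=-k/2L$ and $Q_{\beta\beta}\ge p/6$. In view of (B.1), this proves the lemma. ∎

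## References

[B] L. Battaglia, *Uniform bounds for solutions to elliptic problems on simply connected planar domains*, Proc. Amer. Math. Soc. 147 (2019).

[BCDT] D. Bartolucci, P. Cosentino, R. Dutta, P.-D. Thizy, *Uniqueness of positive solutions of the planar Lane–Emden equation on bounded convex domains*, arXiv:2612.01713.

[BP] S. Baraket, F. Pacard, *Construction of singular limits for a semilinear elliptic equation in dimension 2*, Calc. Var. PDE 6 (1998).

[CLi] W. Chen, C. Li, *Classification of solutions of some nonlinear elliptic equations*, Duke Math. J. 63 (1991).

[CLin] C.-C. Chen, C.-S. Lin, *Topological degree for a mean field equation on Riemann surfaces*, Comm. Pure Appl. Math. 56 (2003).

[CLPZZ] H.-G. Chen, P. Luo, S. Peng, F. Zhong, Y. Zhou, *Uniqueness of positive solutions of the Lane–Emden equation in smooth convex planar domains*, arXiv:2611.39692.

[DGIP] F. De Marchis, M. Grossi, I. Ianni, F. Pacella, *$L^\infty$-norm and energy quantization for the planar Lane–Emden problem with large exponent*, Arch. Math. 111 (2018).

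[DIP] F. De Marchis, I. Ianni, F. Pacella, *Asymptotic profile of positive solutions of Lane–Emden problems in dimension two*, J. Fixed Point Theory Appl. 19 (2017).

[EMP] P. Esposito, M. Musso, A. Pistoia, *Concentrating solutions for a planar elliptic problem involving nonlinearities with large exponent*, J. Differential Equations 227 (2006).

[FLN] D. G. de Figueiredo, P.-L. Lions, R. D. Nussbaum, *A priori estimates and existence of positive solutions of semilinear elliptic equations*, J. Math. Pures Appl. 61 (1982).

[G] M. Grossi, *Asymptotic behaviour of the Kazdan–Warner solution in the annulus*, J. Differential Equations 223 (2006).

[ILY] I. Ianni, P. Luo, S. Yan, *Morse index, topological degree and local uniqueness of multi-spikes solutions to the Lane–Emden problem in dimension two*, arXiv preprint (2025).

[KPV] M. Kowalczyk, A. Pistoia, G. Vaira, *Maximal solution of the Liouville equation in doubly connected domains*, J. Funct. Anal. 277 (2019).

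[KS] N. Kamburov, B. Sirakov, *Uniform a priori estimates for positive solutions of the Lane–Emden equation in the plane*, Calc. Var. PDE 57 (2018).

[SS] E. Sandier, S. Serfaty, *Limiting vorticities for the Ginzburg–Landau equations*, Duke Math. J. 117 (2003).

[T] P.-D. Thizy, *Sharp quantization for Lane–Emden problems in dimension two*, Pacific J. Math. 300 (2019).
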